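# On Round-Optimal Partially Fair Multi-party Computation with Any Number of Corruptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without an honest majority, fair computation is impossible in general. One asks instead for $1/p$-security: the protocol should imitate a fully fair ideal computation up to error $1/p$. Cleve's bound shows that this takes $\Omega(p)$ rounds, and Gordon and Katz matched it for two parties with polynomial-size domains. For general multi-party functions, a round count linear in $p$ was known only when fewer than two thirds of the parties are corrupted. Haitner and Tsfadia asked for the general case, which we settle. Under standard assumptions, every $n$-party function with $D$ possible input vectors has a $1/p$-secure protocol with $p\,D^{n^2}2^{O(n^4)}$ rounds against any number of malicious corruptions. The previous bound for this setting grew as $p^{2^{O(n)}}$. Our protocol hides a random switching round behind a Z-channel whose false alarms are correct for every party they reach. The information that these alarms leak is cancelled exactly by a signed correction.

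## I. Introduction

Suppose that $n$ parties want to compute a function of their private inputs. A corrupted party may leave as soon as it learns the result, before the others do. Cleve [1] proved that without an honest majority this cannot be prevented: every $r$-round protocol for the XOR of bits has error $\Omega(1/r)$. Gordon and Katz [2] therefore introduced *$1/p$-security*, which allows an error of $1/p$. For two parties and polynomial-size domains, they achieved it with a number of rounds linear in $p$.

Less is known for more parties. Linear dependence on $p$ is possible when fewer than $2n/3$ parties are corrupted [3], [4]. For an arbitrary number of corruptions, the protocol of Beimel, Lindell, Omri and Orlov [4] uses $(p|\mathcal Z|)^{2^{O(n)}}$ rounds, where $\mathcal Z$ is the range. Haitner and Tsfadia [5, Sec. 1.4] asked for many-party protocols with error of order $1/r$, in analogy with [2].

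The obstacle is described in [5, Sec. 1.3.1]. Two-party protocols switch from dummy backup values to the true output at a secret round. With three or more parties, the backup of a group is a whole protocol. After the switch, that protocol must return the true output whatever happens. A corrupted group can read its own backup, test whether it has this property, and so detect the switch.

Our protocol has parallels with the synchronization method of Shi and Shen [6] for multi-player bandits on a jammed channel. That method rests on three observations:

- Errors are one-sided, as in a Z-channel.
- An error that reaches all players is harmless.
- If the decisive round is random, the adversary has to hit it exactly.

We create such a Z-channel on purpose. Each party receives a flag that is occasionally raised before the switch, and a group treats the result as final when all its flags are raised. A false alarm is then shared by the whole group and agrees with all its inputs, so it need not be rarer than $1/p$. The flags do leak information about honest inputs. The main new step is to cancel this leak exactly.

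**Table I. Rounds for $1/p$-security.** Here $d$ bounds the size of each party's domain, and $D\le d^n$ is the number of input vectors.

| Setting | Reference | Rounds |
|---|---|---|
| Lower bound, XOR | [1] | $\Omega(p)$ |
| Two parties | [2] | $O(pd)$ |
| Fewer than $2n/3$ corruptions | [3], [4] | $p\,d^{2^{O(n)}}$ |
| Any number of corruptions | [4] | $(p\lvert\mathcal Z\rvert)^{2^{O(n)}}$ |
| Any number of corruptions | this work | $p\,D^{n^2}2^{O(n^4)}$ |

Section II reviews earlier work and Section III states the problem. Sections IV and V give the protocol, and Section VI analyzes it. Section VII discusses its limits and Section VIII concludes. All proofs are in the Appendix.

## II. Related Work

### A. Overall Review

**Partial fairness.** Besides bounded domains, [2] and [4] treat functions with a polynomial-size range. It is shown in [4] that no general result is possible for polynomial-size domains once $n$ is super-constant.

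**Coin flipping.** This is the special case of XOR on random inputs. Moran, Naor and Segev [7] obtained bias $O(1/r)$ for two parties, and [8] extended this to fewer than $2n/3$ corruptions. For three parties, [5] and [9] come within logarithmic factors. For larger $n$, the bound of [9] is about $r^{-1/2-1/(2^{n-1}-2)}$. These protocols have no private inputs to protect.

**Ideas taken from earlier work.** In cryptography the secret switching round predates [6]; see [10], [11], [7]. Our Lemma 2 is a form of the stopping lemma of [2]. Dummy outputs computed from random inputs appear in [11], [2]. A dealer who keeps a shared backup for each subset appears in [8], [4]. Hidden parameters that persist across rounds are related to the hiding share generator of [5].

### B. Comparison with [4]

The bounded-range protocols of [2] and [4] conceal the switch with outputs that may be wrong. Each such decoy must be rarer than $1/p$, and many must occur together to fool a large coalition. This produces the high power of $p$. Our decoys are legitimate outputs, and their probability does not depend on $p$.

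The dependence on $n$ also improves from doubly to singly exponential. For Boolean inputs, our protocol is efficient for $O(\log^{1/4}\kappa)$ parties with any number of corruptions, where $\kappa$ is the security parameter. The bounded-domain protocol of [3], [4] reaches $O(\log\log\kappa)$ parties, with fewer than two thirds corrupted.

## III. Problem Formulation

### A. The partially fair computation problem

There are $n\ge2$ parties in a synchronous network with broadcast. Party $j$ holds $x_j\in X_j$. Let $\mathcal X=\prod_jX_j$ and $D=|\mathcal X|$. All parties should learn $f(x)$, where $f:\mathcal X\to\mathcal Z$ is deterministic and computable in polynomial time. Corollary 2 adds randomness and private outputs.

A static, malicious, rushing adversary controls a set $B$. The honest set $H=[n]\setminus B$ is nonempty. In the *ideal model*, a simulator chooses inputs $b$ for the corrupted parties, and everyone receives $f(x_H,b)$. The simulator cannot abort.

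**Definition 1** ([2]). A protocol is *$1/p$-secure* if every efficient adversary has an efficient simulator with the following property. For all inputs and auxiliary inputs, no efficient nonuniform distinguisher has advantage above $1/p+\mathrm{negl}(\kappa)$ between the real and ideal joint distributions of the adversary's output and the honest outputs.

In a computation with *identifiable abort*, the adversary first sees the corrupted parties' outputs. It then either releases the honest outputs or names a corrupted party. In the second case the honest parties learn only that name.

**Assumption 1.** One-way functions exist. Every polynomial-time randomized functionality can be securely computed with identifiable abort, against any number of corruptions, in $\mathrm{poly}(n)$ rounds.

This is the usual tool in the area. Constant-round protocols are obtained from oblivious transfer by a variant of [12]; see [8] and [9, Sec. 1.2].

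**A motivating example.** In a sealed-bid auction, a coalition might learn the result, leave, and force a rerun without its bids. Under Definition 1 it must choose its bids before it learns anything, up to error $1/p$.

### B. The dealer game

We first design the protocol for a trusted dealer. There is an *active set* $S$, initially $[n]$. Every nonempty $U\subseteq S$ has a current *entry* $Y_U$, which tells its members how to continue if they are left alone. The entry is *visible* if $U\subseteq B$ and *live* if $U\supseteq H$. The adversary reads only visible entries, and only live entries are ever run.

In each *step*, the dealer prepares a *table* with one new entry for every nonempty proper subset of $S$. It shows the visible entries to the adversary, who has two options:

- *Accept.* The new entries replace the current ones.
- *Abort* in the name of a corrupted $j\in S$. The table is discarded and $S$ becomes $S\setminus\{j\}$.

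## IV. Protocol Outline

The protocol uses the constants

$$\delta=\frac1{2D\,4^{n^2}},\qquad \epsilon=\Big(\frac\delta2\Big)^n,\qquad c=\frac{(\epsilon/n)^{n-1}}D,\qquad m=\Big\lceil\frac{10nDp}c\Big\rceil .$$

Let $\Theta=\{0,\frac1n,\dots,\frac{n-1}n\}$ and $w(k/n)=(-1)^{n-1-k}\binom nk$. Since $n$-th finite differences vanish on polynomials $q$ of degree below $n$,

$$\sum_{\theta\in\Theta}w(\theta)\,q(\theta)=q(1).\tag{1}$$

### A. Entries

For $u\in\mathcal X$, let $u[U]$ be $u$ with its coordinates in $U$ replaced by the true inputs $x_U$. An entry for $U$ stores $x_U$, its kind, and the following data.

- $\mathsf{Final}(u)$, where $u_U=x_U$, stores $f(u)$.
- $\mathsf{Open}(u,\theta)$, where $\theta\in\Theta^U$, stores $\theta$ and the values $f(u[U'])$ for all nonempty $U'\subseteq U$.
- $\mathsf{Tilted}(u,\lambda)$ stores $\lambda$ and $f(u)$. Here $|\lambda|\le\delta$, and $\lambda=0$ unless $u_U=x_U$.

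The *reference* $u$ is **not stored** and is never shown to the adversary. We track it only for the analysis.

When $\mathsf{Tilted}(u,\lambda)$ is run, it is first *resolved* into $\mathsf{Open}(u',\theta)$ with probability

$$R_{u,\lambda}(u',\theta)=\frac{1-\lambda}{D\,n^{|U|}}+\lambda\,\mathbf 1\{u'=u\}\prod_{j\in U}w(\theta_j).\tag{2}$$

### B. Phases

In the *set-up*, the active parties give their inputs to the dealer, and invalid inputs are replaced by defaults. The dealer prepares $Y_U=\mathsf{Tilted}(u^0,0)$ for every nonempty $U\subseteq S$, where $u^0$ is a fixed public vector. If the adversary aborts, the named party is removed and the set-up is repeated. Otherwise a phase begins.

> **Algorithm 1: a phase on $S$**
> 1. If $Y_S$ is Tilted, resolve it. Let $u$ be the reference of the resulting entry.
> 2. If $|S|=1$, the remaining party outputs $f(u[S])$ and stops.
> 3. Draw a secret $\tau$ uniformly from $\{2,\dots,m+1\}$.
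> 4. Perform steps $i=1,\dots,m+1$. If $Y_S$ is Open and $i<\tau$, the table is a fresh *masking table* from Algorithm 2. Otherwise all its entries are $\mathsf{Final}(u[S])$.
> 5. On an abort by $j$, start a new phase on $S\setminus\{j\}$ with the current entries.
> 6. After step $m+1$, each party outputs the value in its singleton entry.

The vector $u[S]$ of the last phase is the *effective input*. It agrees with $x$ on $H$, and all honest parties output its value under $f$. If nobody aborts, the effective input is $x$.

## V. Masking the Switch

For $t\in\{-\delta,\delta\}^n$, define

$$\pi(t)=2^{-n}\Big(1-\epsilon\prod_{k=1}^n\big(1+t_k/\delta^2\big)\Big).$$

These numbers are nonnegative and sum to $1-\epsilon$. Every multi-affine function $G$ on $\mathbb R^n$ satisfies

$$\sum_t\pi(t)\,G(t)=G(\mathbf 0)-\epsilon\,G(\mathbf 1).\tag{3}$$

Appendix A verifies these facts.

> **Algorithm 2: a masking table for $Y_S=\mathsf{Open}(u,\theta)$**
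> 1. Draw $v$ uniformly from $\mathcal X$.
> 2. *Lock* each $j\in S$ independently with probability $\theta_j$.
> 3. Independently of the locks, give each $j\in S$ a flag and a vector $t_j\in\mathbb R^n$, independently across parties.
>    - If $v_j\ne x_j$, then $j$ is unflagged and $t_j=\mathbf 0$.
>    - If $v_j=x_j$, then with probability $\epsilon$ party $j$ is *flagged* and $t_j=\mathbf 1$. For each $t$, with probability $\pi(t)$ it is unflagged and $t_j=t$.
> 4. The entry of each nonempty $U\subsetneq S$ is:
>    - $\mathsf{Open}(u,\theta_U)$, if some member is locked;
>    - otherwise $\mathsf{Final}(v)$, if all members are flagged;
>    - otherwise $\mathsf{Tilted}\big(v,\prod_{j\in U}t_{j,|U|}\big)$.

**Z-channel model.** After the switch, the visible entries always look final. Before it, they look exactly the same with probability at least $c$. This crossover probability does not depend on $m$.

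**Shared false alarms.** A flag is raised only when $v_j=x_j$. So a Final entry is a correct output for all its members. All its subsets hold Final entries with the same value, and further aborts cannot change that value.

**Cancelling the leak.** The adversary may learn both $f(v)$ and the flag of an honest party $h$. An unraised flag is evidence that $v_h\ne x_h$. By (3), the unflagged cases together behave like tilt $0$ minus $\epsilon$ times tilt $1$. A tilt of $1$ makes (2) a signed measure. By (1), this measure acts as if $h$ were always locked, so the effective input stays at $v$, just as for a Final entry.

## VI. Performance Analysis

**Theorem 1.** Let Assumption 1 hold, and let $p$ and $D^{n^2}2^{n^4}$ be polynomially bounded in $\kappa$. Then $f$ has an efficient $1/p$-secure protocol against any number of corruptions, with at most
$$p\,D^{n^2}\,2^{O(n^4)}$$
rounds. In particular, this covers every constant $n$ with polynomial-size domains.

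**Corollary 1 (optimal rate).** Under Assumption 1, every fixed $n$-party function on a finite domain has $1/p$-secure protocols with $O(p)$ rounds. For every $n\ge2$, the XOR of $n$ bits requires $\Omega(p)$ rounds.

**Corollary 2 (general functionalities).** Suppose that a functionality uses $s$ random bits and gives each party a private output in $\mathbb Z_g$. Then Theorem 1 holds for it with $D$ replaced by $D(g2^s)^n$.

### A. Proof sketch: the Z-channel

Fix $B$ and the corrupted inputs. Write elements of $\mathcal X$ as $(a,b)$, with $a\in X_H$ and $b\in X_B$. From now on, $a=x_H$ denotes the honest inputs.

**Lemma 1.** Consider a masking table for $\mathsf{Open}(u,\theta)$ on $S\supseteq H$.

1. Its visible part does not involve the locks, flags or vectors of honest parties.
2. The law of its visible part depends only on $x_{S\cap B}$, $\theta_{S\cap B}$ and the values $f(u[U])$ for $U\subseteq S\cap B$.
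3. With probability at least $c$, its visible part equals that of the table whose entries are all $\mathsf{Final}(u[S])$.

**Lemma 2.** In a phase that runs an Open entry, the adversary aborts exactly at step $\tau$ with probability at most $1/(cm)$.

### B. Proof sketch: cancellation

An *outcome* is a pair $(V,b)$, where $V$ is the adversary's view and $(a,b)$ is the effective input. A starting position and an adversary define a family $(P_a)_{a\in X_H}$ of laws on outcomes.

**Definition 2.** A family $(Q_a)$ of signed measures on outcomes is *ideal* if, for every $b$:

1. $\sum_VQ_a(V,b)$ does not depend on $a$;
2. $Q_a(\cdot,b)=Q_{a'}(\cdot,b)$ whenever $f(a,b)=f(a',b)$.

A family $(P_a)$ is *$\eta$-ideal* if some ideal family satisfies $\|P_a-Q_a\|_1\le\eta$ for all $a$.

Ideal families form a linear space. In the analysis we allow $\mathsf{Tilted}(v,\lambda)$ with any real $\lambda$. The weight of a play is then the product of the signed weights of its random choices. The total weight is still $1$, because (2) sums to $1$.

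**Lemma 3.** Let $v=(a,b)$ satisfy $v_S=x_S$. Start a phase on $S$ with all live entries equal to $\mathsf{Final}(v)$, or with all equal to $\mathsf{Tilted}(v,1)$. In either case, the measure on outcomes has mass $1$ and is supported on effective input $v$. For fixed $b$, it depends on $a$ only through $f(v)$.

An *open start* is a position in which every live entry is Open, with parameters $(u,\theta)$ that do not depend on $a$. Different entries may have different parameters.

**Lemma 4.** Draw a masking table for $\mathsf{Open}(u,\theta)$ on $S$, where $(u,\theta)$ does not depend on $a$. Let $\mu$ be the law of its visible part. Fix a value $y$, a set $S'$ with $H\subseteq S'\subsetneq S$, and an adversary. Start a phase on $S'$ from this table. Let $P^y_a$ be the measure of the outcome, restricted to the event that the visible part is $y$. Then
$$P_a^y=\mu(y)\,M_a+E_a .$$
Here $(E_a)$ is ideal, and $(M_a)$ is a convex combination of families arising from open starts on $S'$, with coefficients independent of $a$.

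**Lemma 5.** From an open start on $S$, every adversary produces a $\dfrac{2|S\setminus H|}{cm}$-ideal family.

### C. Proof sketch: simulation

The signed measures never need to be sampled. The simulator only reruns the actual game with dummy inputs.

**Lemma 6.** Every efficient adversary in the dealer game has an efficient simulator with statistical error at most $1/p+\mathrm{negl}(\kappa)$.

**Lemma 7.** Under Assumption 1, the dealer can be replaced by at most $n(m+2)$ sequential computations with identifiable abort, at a negligible cost in distinguishing advantage.

## VII. Discussions

**Dependence on the domain.** The dependence on $p$ is optimal, but we do not claim this for $D^{n^2}2^{O(n^4)}$. Whether $p\cdot\mathrm{poly}(D)$ rounds suffice for all $n$ remains open.

**Large domains with a small range.** Our false alarms come from guessing the inputs. Theorem 1 therefore does not improve on [4] when the domain is super-polynomial.

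**The error event.** An adversary who hits the switching round may learn a second value of $f$ in a later phase. Definition 1 permits this within the error $1/p$. We make no separate claim of privacy with negligible error.

## VIII. Conclusions

For any constant number of parties and polynomial-size domains, partial fairness costs a number of rounds linear in $p$, however many parties are corrupted. This matches Cleve's bound in $p$ and answers the question of [5] for such functions. The protocol combines a random switching round, one-sided false alarms shared by the group they reach, and an exact cancellation of what those alarms reveal.

## Appendix

### A. The protocol is well defined

**The weights $\pi$.** We have $\big|\prod_k(1+t_k/\delta^2)\big|\le(1+1/\delta)^n\le1/\epsilon$, so $\pi\ge0$.

It suffices to check (3) on a monomial $t_K=\prod_{k\in K}t_k$. For $t$ uniform on $\{\pm\delta\}^n$,
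$$\mathbb E[t_K]=\mathbf 1\{K=\emptyset\},\qquad \mathbb E\Big[t_K\prod_k(1+t_k/\delta^2)\Big]=1 .$$
These are the values of $t_K$ at $\mathbf 0$ and at $\mathbf 1$. Taking $G=1$ gives $\sum_t\pi(t)=1-\epsilon$.

**The resolution law.** By (1), the weights $w$ sum to $1$, so (2) sums to $1$. Also $|w|\le2^n$ and $n^n\le2^{n^2}$. For $|\lambda|\le\delta$, the first term of (2) is therefore at least $1/(2D2^{n^2})=\delta2^{n^2}$. This bounds the absolute value of the second term, so (2) is a probability distribution.

A Tilted entry made by Algorithm 2 has an unflagged member, so $|\lambda|\le\delta$. Its tilt is zero unless $v_U=x_U$.

**Stored data suffice.** Running an Open or Final entry uses only its stored data. Now consider $\mathsf{Tilted}(u,\lambda)$ with $\lambda\neq0$. Then $u_U=x_U$, so all values stored in $\mathsf{Open}(u,\theta)$ equal $f(u)$. The stored data after resolution therefore have the same law if $u$ is replaced by any $\hat u$ with $\hat u_U=x_U$ and $f(\hat u)=f(u)$. Such a $\hat u$ is found by enumeration. If $\lambda=0$, the reference plays no role.

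**Efficiency.** All probabilities are rationals of polynomial bit length. Each step can be sampled in time $\mathrm{poly}(\kappa,D,2^n)$, up to negligible statistical error.

### B. Proofs of Lemmas 1 and 2

**Proof of Lemma 1.** A visible entry is determined by $f(v)$, by the inputs, locks, flags and vectors of its corrupted members, and by the data inherited from $Y_S$. The vector $v$ is uniform. Given $v$, the law of party $j$'s variables depends only on $v_j$, $x_j$ and $\theta_j$. This proves the first two claims.

With probability $1/D$ we have $v=u[S]$. Given this, each corrupted $j\in S$ is unlocked and flagged with probability $(1-\theta_j)\epsilon\ge\epsilon/n$, independently. There are at most $n-1$ such parties. If all of them are unlocked and flagged, every visible entry is $\mathsf{Final}(u[S])$. ∎

**Proof of Lemma 2.** Fix the entry being run. Let $y^*$ be the visible part shown from step $\tau$ on, and let $I$ be the abort step. Let $I^0$ be the abort step when the adversary is shown independent masking tables at every step. By Lemma 1,
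$$\Pr(I=i\mid\tau=i)=\Pr(I^0=i\mid\text{step $i$ shows }y^*)\le\Pr(I^0=i)/c .$$
Multiply by $\Pr(\tau=i)=1/m$ and sum over $i$. ∎

### C. Proofs of Lemmas 3 and 4

Throughout, we fix the adversary's coins and one honest party $h$.

**Proof of Lemma 3.** If all live entries are $\mathsf{Final}(v)$, they remain so. The new visible entries contain only corrupted inputs and $f(v)$, and the claim follows.

Now let all live entries be $\mathsf{Tilted}(v,1)$, and resolve them in advance. The entry for $U$ becomes $\mathsf{Open}(v,\theta^U)$, where each coordinate $\theta^U_j$ independently has signed weights $w$. Fix all coordinates with $j\ne h$.

The numbers $\theta^U_h$, and the copies inherited by later entries, are used only as probabilities of locking $h$. By Lemma 1, this lock does not affect the visible part of a table. We may therefore postpone drawing it until an abort causes a live entry of that table to be run.

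Each abort requires at most one such draw, and there are at most $n-1$ aborts. So the probability of each outcome is a polynomial of total degree at most $n-1$ in the variables $\theta^U_h$. By (1), summing against the weights $w$ has the same effect as setting every $\theta^U_h=1$.

With these values, $h$ is locked in every masking table. Note that $v[U]=v$ for all $U\subseteq S$. By induction over steps, every live entry is either $\mathsf{Final}(v)$ or $\mathsf{Open}(v,\theta)$ with $\theta_h=1$. Hence the effective input is $v$. By Lemma 1, the law of the view depends on $a$ only through $f(v)$.

Summing over the remaining coordinates preserves these properties and gives total mass $1$. ∎

**Proof of Lemma 4.** Condition on $v$, on all locks, and on the flags and vectors of all parties other than $h$. These determine the visible part, and we keep only the cases in which it is $y$.

Let $G(t)$ be the measure on outcomes when $h$ is unflagged and $t_h=t$. Let $G^*$ be the measure when $h$ is flagged.

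The active set shrinks with each abort, so a play runs at most one entry of each size from this table. The resolution weights of an entry of size $k$ are affine in $t_k$ and involve no other coordinate of $t$. Hence $G$ is multi-affine. By (3), averaging over the flag and vector of $h$ gives

$$G(\mathbf 0)+\epsilon\,\mathbf 1\{v_h=x_h\}\,\big(G^*-G(\mathbf 1)\big).\tag{4}$$

*The first term.* In $G(\mathbf 0)$, a live entry is $\mathsf{Open}(u,\theta_U)$ if it has a locked member. Otherwise it has tilt $0$ and resolves uniformly. So $G(\mathbf 0)$ is a mixture of open starts that depends on the conditioning only through the locks. The joint law of the locks and the visible part does not depend on $a$. Averaging this term gives $\mu(y)M_a$.

*The second term.* Call a set $U$ with $H\subseteq U\subseteq S'$ *marked* if no member is locked and all members other than $h$ are flagged. Every live subset of a marked set is marked.

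The games defining $G^*$ and $G(\mathbf 1)$ have identical entries at unmarked live sets. At marked sets they have $\mathsf{Final}(v)$ and $\mathsf{Tilted}(v,1)$, respectively.

The second term of (4) thus vanishes unless all honest parties are unlocked, all of them other than $h$ are flagged, and $v_h=x_h$. In that case $v=(a,b)$ for some $b$. For each $b$, this case carries the weight
$$D^{-1}\epsilon^{|H|}\prod_{j\in H}(1-\theta_j),$$
which does not depend on $a$. The law of the corrupted parties' variables given $v$ does not depend on $a$ either. Whether the visible part equals $y$ depends on $a$ only through $f(v)$. Fix $b$ and the corrupted parties' variables.

Plays that never run a marked entry of the table have equal weights in the two games, and they cancel. An accepted step replaces all entries for proper subsets. So every other play begins with a possibly empty sequence of phases on unmarked entries, each aborted at step $1$, followed by a phase on a marked entry. This initial segment has the same weight in both games.

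We claim that this weight depends on $a$ only through $f(v)$. Since $\tau\ge2$, the segment shows only masking tables. Each comes from $\mathsf{Open}(u,\cdot)$ or from a resolved Tilted entry. By (2), the latter is a linear combination, with coefficients independent of $a$, of two kinds of entries:

- Open entries with a uniform reference;
- Open entries with reference $v$, which occur only if $v_U=x_U$.

By Lemma 1, the visible law does not depend on $a$ when the reference is $u$ or uniform. When the reference is $v$, it depends on $a$ only through $f(v)$. This proves the claim.

From the first marked entry on, Lemma 3 applies to both games. Both continuations have mass $1$, have effective input $v$, and depend on $a$ only through $f(v)$.

Therefore $G^*-G(\mathbf 1)$ has mass $0$, is supported on outcomes $(V,b)$, and depends on $a$ only through $f(a,b)$. Summing over the corrupted parties' variables and over $b$ gives an ideal family $(E_a)$. ∎

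### D. Proof of Lemma 5

We use induction on $k=|S\setminus H|$. Ideal families are closed under averaging, so we may fix the adversary's coins. Let $Y_S=\mathsf{Open}(u,\theta)$.

If $k=0$, the adversary sees nothing and the outcome has $b=u_B$. This family is ideal.

Let $k\ge1$. Let $I$ be the abort step in the first phase, with $I=\infty$ if there is no abort. By Lemma 1, the law $\mu$ of a visible masking table does not depend on $a$. We split $P_a$ into two parts.

*The part with $I<\tau$.* Fix $\tau$, a step $i<\tau$, and visible parts $y_1,\dots,y_i$ on which the adversary first aborts at step $i$, naming $j$. This history has probability
$$\omega=m^{-1}\prod_{l\le i}\mu(y_l),$$
which does not depend on $a$.

If $i=1$, the game continues from an open start on $S\setminus\{j\}$.

If $i\ge2$, it continues from table $i-1$, which is independent of the other tables. By Lemma 4, the history contributes an ideal family plus $\omega$ times a convex combination of open starts on $S\setminus\{j\}$.

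The numbers $\omega$ sum to at most $1$. By induction, this part is $2(k-1)/(cm)$-ideal.

*The part with $I\ge\tau$.* Modify the game so that an abort at step $\tau$ replaces all current entries by $\mathsf{Final}(u[S])$. By Lemma 2, this changes the measure by at most $2/(cm)$ in $\ell_1$.

In the modified game, the effective input on this event is $u[S]=(a,b^*)$, where $b^*$ does not depend on $a$. The view depends on $a$ only through $f(a,b^*)$. The event itself is determined by $\tau$ and the visible masking tables, so its probability does not depend on $a$. The modified part is therefore ideal.

Adding the two errors completes the induction. ∎

### E. Proof of Lemma 6

The set-up shows nothing that depends on honest inputs. The simulator runs it and saves the adversary's state once it succeeds.

All entries now have tilt $0$, so the position is a convex combination of open starts. By Lemma 5, the family $(P_a)$ for the rest of the game is $\eta$-ideal, with $\eta=2(n-1)/(cm)$. Here the view includes the adversary's remaining coins.

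The simulator proceeds as follows, tracking the references in each run.

1. Run the game from the saved state with a fixed dummy honest input $a_0$. Let $b$ be the corrupted part of the effective input.
2. Send $b$ to the trusted party and receive $z=f(a,b)$.
3. By enumeration, find the first $a_b\in X_H$ with $f(a_b,b)=z$.
4. Rerun the game from the saved state with honest input $a_b$, independently and at most $m$ times. Output the adversary's output from the first run whose effective input is $(a_b,b)$. If there is none, fail.

Write $q_{a'}(b)=\sum_VP_{a'}(V,b)$. Fix $b$ and let $q=q_{a_b}(b)$. The two conditions of Definition 2 give
$$|q_{a_0}(b)-q|\le2\eta,\qquad \|P_{a_b}(\cdot,b)-P_a(\cdot,b)\|_1\le2\eta .$$

Let $\widetilde P$ be the measure produced by successful simulations. Then $\widetilde P(\cdot,b)$ is proportional to $P_{a_b}(\cdot,b)$ and has mass $q_{a_0}(b)\big(1-(1-q)^m\big)$. Hence
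$$\|\widetilde P(\cdot,b)-P_{a_b}(\cdot,b)\|_1\le|q_{a_0}(b)-q|+q(1-q)^m\le2\eta+\frac1m\le3\eta .$$

Summing over $b$ gives $\|\widetilde P-P_a\|_1\le5D\eta$. The failure probability is therefore also at most $5D\eta$.

In both worlds the honest output is $f(a,b)$. So the statistical distance is at most $5D\eta\le1/p$, apart from negligible sampling error. The simulator runs the game at most $m+1$ times and is efficient. ∎

### F. Proofs of Lemma 7, Theorem 1 and the corollaries

**Proof of Lemma 7.** Encode entries as strings of a fixed length, and XOR-share each entry among the members of its set. The state of a phase, namely the resolved entry and $\tau$, is shared among $S$ in the same way.

One computation with identifiable abort implements each set-up and each step. It gives all active parties commitments to all new shares, and it gives each share and its opening to the owner. We use the statistically binding, computationally hiding commitments of [13], with the receiver's random string drawn inside the computation.

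A step takes the commitments to $Y_S$, or to the phase state, as a public parameter. The parties supply the openings. If an opening is invalid, the computation outputs only the name of the first offender, which counts as an abort. There are at most $n$ set-ups and at most $n$ phases, hence at most $n(m+2)$ computations.

We now change the experiment in three stages. Each change has a negligible effect.

1. By the sequential composition theorem [14], replace the computations by ideal calls.
2. By binding, every step without an offender operates on the shares that were dealt. So a single dealer may keep the entries itself and check only the corrupted parties' openings.
3. Honest openings are now unused. By hiding, replace all commitments to honest shares by commitments to zero strings.

In the last experiment, the corrupted shares of any set with an honest member are uniform and independent of the shared string. The shares of a visible entry are a uniform sharing of that entry. An efficient dealer-game adversary can therefore generate all messages from the visible entries and forward the aborts. ∎

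**Proof of Theorem 1.** Lemmas 6 and 7 give $1/p$-security. The definitions give
$$\frac1c=D\,n^{n-1}\big(4D\,4^{n^2}\big)^{n(n-1)},$$
so $m\le p\,D^{n^2-n+2}\,2^{O(n^4)}$. Each of the at most $n(m+2)$ computations takes $\mathrm{poly}(n)$ rounds. Since $n\ge2$, the stated bound follows. ∎

**Proof of Corollary 1.** The upper bound is Theorem 1.

For the lower bound we use Cleve's theorem [1]. Suppose that the parties of an $r$-round two-party protocol output the same bit with probability at least $1/2+\gamma$. Then an efficient aborting attack biases an honest party's output by $\Omega(\gamma/r)$.

Run a $1/p$-secure XOR protocol on uniform bits, with $p\ge4$, and split the parties into two groups. An honest run gives agreement with probability at least $2/3$ for large $\kappa$. The ideal output is uniform, so every efficient attack has bias at most $1/p+\mathrm{negl}(\kappa)$. Hence $r=\Omega(p)$. ∎

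**Proof of Corollary 2.** Party $j$ extends its input by uniform $\rho_j\in\{0,1\}^s$ and $k_j\in\mathbb Z_g$. Apply Theorem 1 to the deterministic function that evaluates the functionality with randomness $\bigoplus_j\rho_j$ and publishes $(z_j+k_j)_j$, where $z_j$ is party $j$'s output. Each party then removes its own pad.

When the resulting simulator submits extended inputs, forward their original parts to the trusted party. Answer with the padded corrupted outputs and with uniform values in the honest coordinates. One honest $\rho_h$ makes the randomness uniform, and the honest pads are uniform and independent. So this reduction adds no error. ∎
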